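# Stochastic differential equations with non-Lipschitz coefficients: the exact modulus of continuity for pathwise uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the moduli of continuity $\rho$ of a uniformly elliptic diffusion coefficient which guarantee pathwise uniqueness. In dimension $d\ge2$ they are exactly those with $\int_0 r\rho(r)^{-2}dr=\infty$, and the drift may then be any bounded Borel function. In particular, there are uniformly elliptic equations, with a coefficient that is Hölder continuous of every order less than one, which have no strong solution from any starting point.

## 1. Introduction

Let $W$ be a Brownian motion in $\mathbb R^m$, let $\sigma:\mathbb R^d\to\mathbb R^d\otimes\mathbb R^m$ be continuous, and let $b:\mathbb R^d\to\mathbb R^d$ be Borel. Consider the Itô equation
$$dX_t=\sigma(X_t)\,dW_t+b(X_t)\,dt,\qquad X_0=x_0. \tag{1}$$
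Suppose that the coefficients are bounded and that $\sigma$ is *uniformly elliptic*, that is, $\sigma\sigma^*\ge cI$ with $c>0$. Then (1) has a weak solution, unique in law [SV]. If pathwise uniqueness holds, this solution is strong [YW]. We ask how much continuity of $\sigma$ is needed for that.

A *modulus* is a continuous, concave, nondecreasing function $\rho$ on $[0,\infty)$ which vanishes only at $0$. We say that $\sigma$ has modulus $\rho$ if $\|\sigma(x)-\sigma(y)\|\le\rho(|x-y|)$ for all $x,y$, where $\|\cdot\|$ is the Hilbert–Schmidt norm. Fang and Zhang [FZ] proved pathwise uniqueness in every dimension when, near $0$, $\sigma$ has modulus $Cr\sqrt{\log(1/r)}$ and $b$ has modulus $Cr\log(1/r)$. Their general statement [FZ, Theorem 3.2] rests on an integral condition which, for the modulus of $\sigma$, reads
$$\int_0^1\frac{r\,dr}{\rho(r)^2}=\infty. \tag{H}$$
This condition goes back to Watanabe and Yamada [WY]. Later extensions such as [LW] relax the side conditions but keep the integral. The examples of non-uniqueness beyond (H) in [WY] and [S] are degenerate.

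Ellipticity is known to help. It permits measurable drifts when $\sigma$ is Lipschitz or belongs to a suitable Sobolev class ([Z], [V], [Zh], [K3]). See [BK] and [LZ] for recent results of this kind, and [LV] for Hölder coefficients acting coordinate by coordinate. In the other direction, Barlow [B] found uniformly elliptic equations on the line with no strong solution, for each Hölder exponent below $1/2$. Le Jan and Raimond [LR] found solutions that are not strong for Hölder continuous isotropic noises, which involve infinitely many Brownian motions. The recent counterexamples in [HR] and [LZ] come from singular time-dependent drifts. To our knowledge it has remained open whether, for $d\ge2$ and a finite-dimensional noise, uniform ellipticity allows (H) to be weakened, for instance to Hölder continuity of some order close to $1$.

We prove that it does not. **For $d\ge2$, condition (H) is necessary and sufficient for pathwise uniqueness in the class of uniformly elliptic coefficients with modulus $\rho$.** When (H) holds, the drift needs no continuity. When (H) fails, there is a diagonal $\sigma$ with modulus $\rho$, as close to the identity as we wish, such that the driftless equation has no strong solution from any point. We also obtain the exact condition for $d=1$, for scalar coefficients, and for planar rotations. Finally, we show that pathwise uniqueness holds for nondegenerate coefficients in the Zygmund class, although these may violate (H). The large deviation part of [FZ] is not considered here.

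The idea behind the counterexamples is the following. Two solutions at distance $r$ need a time of order $r^2/\rho(r)^2$ to double their distance. During that time each of them crosses many oscillations of $\sigma$, so their difference feels only a spatial average of its covariance. The sum of these times over dyadic scales is finite exactly when (H) fails. We make this rigorous by taking a lacunary series for $\sigma$ and adding an explicit corrector to a Lyapunov function of the averaged operator. This is the perturbed test function method of [PSV]. The averaged picture is the one in [LR], and shears at many scales are also used in [HR].

The paper is arranged as follows. Section 2 contains the uniqueness results, and Section 3 states the converse. Section 4 constructs the lacunary series, and Section 5 reduces the converse to finding Lyapunov functions. These are given in Section 6 for scalar coefficients and rotations, and in Section 7 for the remaining planar case.

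We write $A:B=\sum A_{ij}B_{ij}$, and $A^*$ is the transpose of $A$. The relation $f\asymp g$ means that $f/g$ lies between two positive constants.

## 2. Pathwise uniqueness

The first result allows a weight in front of the modulus, as in the mixed Osgood–Sobolev conditions that [L] imposes on the drift.

**Theorem 2.1.** *Let $\sigma$ be continuous with $\sigma\sigma^*$ invertible at every point, and let $b$ be Borel and locally bounded. Assume that*
$$\|\sigma(x)-\sigma(y)\|\le\big(g(x)+g(y)\big)\rho(|x-y|)\qquad\text{for }0<|x-y|\le1, \tag{2}$$
*where the modulus $\rho$ satisfies (H) and $g:\mathbb R^d\to[0,\infty]$ is a Borel function in $L^{2d}_{\rm loc}$. Then pathwise uniqueness holds for (1) up to the lifetime. If the coefficients are bounded and $\sigma$ is uniformly elliptic, then (1) has a unique strong solution for every $x_0$.*

**Proof.** We combine Zvonkin's transformation [Z], [V] with a test function of the type used in [FZ]. Fix a ball $B$ centred at $x_0$. Let $a$ be a bounded, uniformly continuous, uniformly positive definite extension of $\sigma\sigma^*|_B$, and let $\tilde b=b\mathbf 1_B$. We use three classical facts.

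* For a solution $X$ with exit time $\tau_B$, and Borel $\phi\ge0$, we have $E\int_0^{\tau_B}\phi(X_s)ds\le C\|\phi\|_{L^d(B)}$. Up to $\tau_B$, Itô's formula holds for functions in $W^{2,d}(B)$ [K1, Ch. 2].
* For large $\lambda$, the equation $\lambda u-\frac12a:\nabla^2u-\tilde b\cdot\nabla u=\tilde b$ has a solution $u\in W^{2,2d}(\mathbb R^d;\mathbb R^d)$, and $\lambda\|u\|_{2d}+\|\nabla^2u\|_{2d}$ is bounded independently of $\lambda$ [K2, Ch. 6].
* A continuous $v\in W^{1,2d}(\mathbb R^d)$ satisfies $|v(x)-v(y)|\le C|x-y|\,(\mathcal M|\nabla v|(x)+\mathcal M|\nabla v|(y))$, where $\mathcal M$ is the Hardy–Littlewood maximal operator [H].

By the Gagliardo–Nirenberg inequality, $\|\nabla u\|_\infty\le C\lambda^{-1/4}$. Fix $\lambda$ so that this is at most $1/2$, and put $\Phi(x)=x+u(x)$ and $\Sigma=(\nabla\Phi)\sigma$. Since $r\le\rho(r)/\rho(1)$ for $r\le1$, the map $\Sigma$ satisfies (2) on $B$ with the weight $g_1=C(1+g+\mathcal M|\nabla^2u|)\in L^{2d}(B)$.

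Let $X,Y$ be two solutions driven by $W$. Let $\tau$ be the first time that one of them leaves $B$ or that $|X-Y|=1$. The process $U=\Phi(X)-\Phi(Y)$ satisfies $\frac12|X-Y|\le|U|\le\frac32|X-Y|$, and before $\tau$
$$dU=\lambda\big(u(X)-u(Y)\big)dt+\big(\Sigma(X)-\Sigma(Y)\big)dW .$$
As $\rho(2r)\le2\rho(r)$, the drift of $\xi=|U|^2$ is at most $C\big(g_1(X)^2+g_1(Y)^2\big)\rho(\sqrt\xi)^2$. For $\delta>0$ the function
$$\psi_\delta(\xi)=\int_0^\xi\frac{ds}{\rho(\sqrt s)^2+\delta}$$
is concave and $C^1$. The Itô–Tanaka formula and the first fact therefore give
$$E\,\psi_\delta(\xi_{t\wedge\tau})\le C\,E\int_0^\tau\big(g_1(X_s)^2+g_1(Y_s)^2\big)ds\le C\|g_1\|^2_{L^{2d}(B)},$$
with $C$ independent of $\delta$. By (H), $\psi_\delta(\xi)\uparrow\infty$ as $\delta\downarrow0$ for every $\xi>0$. Hence $\xi_{t\wedge\tau}=0$ almost surely, and $X=Y$ until they leave $B$. The ball was arbitrary, so pathwise uniqueness follows. The last assertion follows from weak existence and [YW]. ∎

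**Corollary 2.2.** *The conclusions of Theorem 2.1 hold if (2) is replaced by the Zygmund condition*
$$\|\sigma(x+y)+\sigma(x-y)-2\sigma(x)\|\le C|y|,\qquad x,y\in\mathbb R^d.$$

**Proof.** We verify (2) for each entry $\varphi$ of $\sigma$, using a dyadic martingale in the manner of Makarov [M]. The mollification $\varphi_r$ of $\varphi$ by an even kernel at scale $r$ satisfies $|\varphi-\varphi_r|\le Cr$ and $|\nabla^2\varphi_r|\le C/r$. So on each ball of radius $r$, the function $\varphi$ is within $Cr$ of an affine function.

On each dyadic cube $Q$ of side $2^{-n}$, with outer normal $\nu$, set $M_n=|Q|^{-1}\int_{\partial Q}\varphi\,\nu\,dS$. The boundary integral is additive, so $(M_n)_{n\ge0}$ is a martingale on every unit dyadic cube. If $\ell$ is the affine approximation on the ball of centre $x$ and radius $\sqrt d\,2^{-n}$, then $M_n(x)$ and $M_{n+1}(x)$ are both within $C$ of $\nabla\ell$. Consequently $|M_{n+1}-M_n|\le C$, and
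$$|\varphi(x)-\varphi(y)|\le(|M_n(x)|+C)\,|x-y|\qquad\text{for }2^{-n-1}<|x-y|\le2^{-n}.$$
Let $a_n^2=(n+2)\log(n+2)$. By Azuma's inequality, the part of a unit cube where $|M_n-M_0|>ta_n$ has measure at most $2d\,(n+2)^{-ct^2}$. Summing over $n$, we see that $\sup_n|M_n|/a_n$ is in $L^p_{\rm loc}$ for every finite $p$. Thus (2) holds with a modulus equal to $r\sqrt{\log(1/r)\log\log(1/r)}$ near $0$. This modulus satisfies (H). ∎

**Example 2.3.** Let $s(u)=2+\sum_{k\ge1}2^{-k}\sin(2^ku)$ and $\sigma(x)=\operatorname{diag}(s(x_2),s(x_1))$. The function $s$ is in the Zygmund class, so (1) has a unique strong solution for every bounded Borel drift. However, $s(u)-s(0)\ge cu\log(1/u)$ for small $u>0$, so no modulus of $\sigma$ satisfies (H). Nor is $\sigma$ in $W^{1,1}_{\rm loc}$, since the Fourier coefficients of $s'$ do not tend to $0$.

For $0<r\le1/2$ define the weights
$$\gamma_1(r)=1,\qquad\gamma_2(r)=r\log(1/r),\qquad\gamma_d(r)=r\quad(d\ge3).$$
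For a continuous function $\phi\ge0$ on $[0,\infty)$ put
$$\mathcal N\phi(z)=\int_0^{|z|}k_d(u,|z|)\,\phi(u)\,du,\qquad k_d(u,r)=u^{d-1}\int_u^rs^{1-d}ds. \tag{3}$$
Then $\mathcal N\phi\in C^2(\mathbb R^d)$ and $\Delta\mathcal N\phi(z)=\phi(|z|)$. We have $k_d(u,r)\le\gamma_d(u)$ for $u<r\le1/2$. For fixed $r>0$, the ratio $k_d(u,r)/\gamma_d(u)$ has a positive limit as $u\to0$.

The next result is essentially due to Yamada and Watanabe ([YW], [WY]). We include its short proof.

**Theorem 2.4.** *Let $m=d$ and $b=0$. Assume that $\sigma$ is a scalar function times $I$, or that $d=2$ and $\sigma$ takes values in $SO(2)$. If $\sigma$ has modulus $\rho$ and $\int_0^{1/2}\gamma_d(r)\rho(r)^{-2}dr=\infty$, then pathwise uniqueness holds.*

**Proof.** In both cases $D=\sigma(x)-\sigma(y)$ satisfies $DD^*=d^{-1}\|D\|^2I$. Let $f_\delta=\mathcal N\big(1/(\rho^2+\delta)\big)$. For two solutions $X,Y$, let $\tau$ be the first time that $|X-Y|=1/2$. Itô's formula gives $Ef_\delta(X_{t\wedge\tau}-Y_{t\wedge\tau})\le t/2$. Since $f_\delta(z)\uparrow\infty$ as $\delta\downarrow0$ for every $z\ne0$, we conclude that $X=Y$. ∎

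## 3. Statement of the converse

From now on $m=d$. Consider the driftless equation
$$dX_t=\sigma(X_t)\,dW_t,\qquad X_0=x_0. \tag{4}$$

**Theorem 3.1.** *Let $\rho$ be a modulus and let $\delta>0$. In each of the following cases there is a periodic, uniformly elliptic $\sigma$ of the indicated form, with modulus $\rho$ and $\sup\|\sigma-I\|\le\delta$, for which (a) and (b) below hold.*

* **(S)** *$d\ge1$ and $\int_0^{1/2}\gamma_d(r)\rho(r)^{-2}dr<\infty$, with $\sigma(x)=s(x)I$.*
* **(R)** *$d=2$ and $\int_0^{1/2}\gamma_2(r)\rho(r)^{-2}dr<\infty$, with $\sigma(x)\in SO(2)$.*
* **(D)** *$d=2$ and $\int_0^{1/2}r\rho(r)^{-2}dr<\infty$, with $\sigma(x)=\operatorname{diag}(s(x_2),s(x_1))$.*

*(a) For every $x_0$ there are two solutions $X,Y$ of (4), on the same filtered space and driven by the same Brownian motion, such that $\inf\{t:X_t\ne Y_t\}=0$ almost surely.*

*(b) For every $x_0$ and $T>0$, equation (4) has no strong solution on $[0,T]$.*

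The proof occupies Sections 4 to 7. Together with Section 2 it gives the following characterization.

**Theorem 3.2.** *Let $\rho$ be a modulus. Let $\mathcal C$ be the class of bounded, uniformly elliptic $\sigma:\mathbb R^d\to\mathbb R^d\otimes\mathbb R^d$ with modulus $\rho$. The following statements are equivalent.*

*(i) $\int_0^1r\rho(r)^{-2}dr=\infty$ if $d\ge2$, or $\int_0^1\rho(r)^{-2}dr=\infty$ if $d=1$.*

*(ii) Pathwise uniqueness holds for (1) for every $\sigma\in\mathcal C$, every bounded Borel $b$ and every $x_0$.*

*(iii) For every diagonal $\sigma\in\mathcal C$, equation (4) has a strong solution from at least one point.*

*Likewise, pathwise uniqueness holds for (4) for all scalar $\sigma\in\mathcal C$ if and only if $\int_0^{1/2}\gamma_d\rho^{-2}dr=\infty$. For $d=2$ the same criterion applies to the $SO(2)$-valued $\sigma\in\mathcal C$.*

**Proof.** For $d\ge2$, (i) implies (ii) by Theorem 2.1. For $d=1$ this implication is the known result [RY, Ch. IX, Theorem 3.5]. Statement (ii) implies (iii) by [YW]. If (i) fails, then (iii) fails by Theorem 3.1, using case (D) when $d=2$ and case (S) otherwise. The last two assertions combine Theorems 2.4 and 3.1. ∎

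**Example 3.3.** Let $\rho(r)=r(\log\frac1r)^\beta$ near $0$, with $\beta\ge0$, and let $d\ge2$. Pathwise uniqueness holds throughout $\mathcal C$ if and only if $\beta\le1/2$. So the exponent of [FZ] is optimal even among arbitrarily small perturbations of the identity. For planar scalar coefficients and for planar rotations the threshold is $\beta\le1$. Any $\beta$ above the threshold gives a counterexample that is Hölder continuous of every order less than $1$. In case (R) the solution is itself a planar Brownian motion, by Lévy's theorem.

For $d=1$ and $\rho(r)=r^{1/2}(\log\frac1r)^\beta$ the threshold is $\beta\le1/2$. This sharpens the result of [B] quoted above.

## 4. A lacunary series

Let $\gamma$ be one of $\gamma_1,\gamma_2,\gamma_3$, and assume that $\int_0^{1/2}\gamma\rho^{-2}dr<\infty$. Fix $q\in(1,3/2]$, with $q=3/2$ if $\gamma=\gamma_1$. From here on, constants may depend on $d$, $\rho$ and $q$, unless they are called absolute.

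**Lemma 4.1.** *There are powers of two $2\le\lambda_1<\lambda_2<\cdots$ such that, with $k(r)=\#\{k:\lambda_kr\le1\}$ and $\mu(r)=q^{k(r)}$,*
$$r\mu(r)\le C\rho(r)\quad(0<r\le1),\qquad\int_0^{1/2}\frac{\gamma(r)\,dr}{r^2\mu(r)^2}<\infty. \tag{5}$$

**Proof.** Let $\ell_n=2^n\rho(2^{-n})/\rho(1)$. This sequence is nondecreasing and $\ell_0=1$. On $J_n=(2^{-n-1},2^{-n}]$ we have $\ell_n\le\rho(r)/(\rho(1)r)\le2\ell_n$. With $\Gamma_n=\int_{J_n}\gamma(r)r^{-2}dr$ for $n\ge1$, the assumption gives $\sum\Gamma_n\ell_n^{-2}<\infty$.

Put $\mu_0=1$. Set $\mu_n=q\mu_{n-1}$ if $q\mu_{n-1}\le\ell_n$, and $\mu_n=\mu_{n-1}$ otherwise. Then $\mu_n\le\ell_n$ for all $n$. In the second case $\mu_n>\ell_n/q$, so in both cases
$$\mu_n^{-2}\le q^{-2}\mu_{n-1}^{-2}+q^2\ell_n^{-2}.$$
The ratio $\Gamma_n/\Gamma_{n-1}$ tends to $2$ if $\gamma=\gamma_1$, and to $1$ otherwise. The limit is less than $q^2$. Hence, for some $\theta<1$ and all large $n$,
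$$\Gamma_n\mu_n^{-2}\le\theta\,\Gamma_{n-1}\mu_{n-1}^{-2}+q^2\Gamma_n\ell_n^{-2},$$
and therefore $\sum\Gamma_n\mu_n^{-2}<\infty$. In particular $\mu_n\to\infty$.

Let $n_1<n_2<\cdots$ be the indices with $\mu_n>\mu_{n-1}$, and take $\lambda_k=2^{n_k}$. Then $\mu(r)=\mu_n$ on $J_n$, and (5) follows. ∎

Define
$$h(u)=\sqrt2\sum_{k\ge1}\frac{q^k}{\lambda_k}\sin(\lambda_ku),\qquad\omega(r)=\sum_{k\ge1}q^k\min(r,\lambda_k^{-1}).$$
Both series converge uniformly, because $\lambda_k\ge2^k$. The function $\omega$ is bounded and nondecreasing, and $|h(u)-h(v)|\le C\omega(|u-v|)$. The mean square increment of $h$ is
$$V(u)=\frac1{2\pi}\int_0^{2\pi}\big(h(v+u)-h(v)\big)^2dv=\sum_{k\ge1}\frac{4q^{2k}}{\lambda_k^2}\sin^2\frac{\lambda_ku}2\le4\,\omega(|u|)^2 .$$
We also need a regular substitute $w$ for $V(r)/r^2$, and an error term $\Theta$:
$$w(r)=\sum_{k\ge1}\frac{q^{2k}}{1+\lambda_k^2r^2},\qquad\Theta(r)=\sum_{k\ge1}q^{2k}\min\{(\lambda_kr)^2,(\lambda_kr)^{-2}\}.$$
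The function $w$ is smooth on $(0,\infty)$, and $r^2w(r)$ is increasing. Termwise differentiation gives
$$|rw'(r)|\le2\Theta(r),\qquad|r^jw^{(j)}(r)|\le C_jw(r). \tag{6}$$

**Lemma 4.2.** *For $0<r\le1/\lambda_1$ and $|u|\le r$ we have*
$$\omega(r)^2\asymp r^2w(r)\asymp r^2\mu(r)^2,\qquad V(u)\ge\tfrac12u^2\mu(r)^2, \tag{7}$$
$$|V(u)-u^2w(r)|\le4r^2\Theta(r),\qquad\Theta(r)\le14\,w(r). \tag{8}$$
*Moreover,*
$$\limsup_{r\to0}\frac{\Theta(r)}{w(r)}\le14\,(1-q^{-2}). \tag{9}$$
*Finally, $\omega\le C\rho$ on $(0,\infty)$, and $\omega(r)/r\to\infty$ as $r\to0$.*

**Proof.** Let $k=k(r)\ge1$. We have $\lambda_{k-i}r\le2^{-i}$ for $0\le i<k$, and $\lambda_{k+i}r>2^{i-1}$ for $i\ge1$. Since $q\le3/2$, it follows that
$$\Theta(r)\le q^{2k}\Big(\sum_{i\ge0}4^{-i}+4\sum_{i\ge1}(9/16)^i\Big)\le7q^{2k},\qquad rq^k\le\omega(r)\le r\sum_{j=1}^kq^j+6rq^k .$$
Also
$$\tfrac12\sum_{j=1}^kq^{2j}\le w(r)\le\sum_{j=1}^kq^{2j}+\Theta(r).$$
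These bounds give the first part of (7) and the second part of (8). They give (9) as well, since $k(r)\to\infty$ as $r\to0$. The $k$-th term of $V(u)$ alone gives the lower bound in (7).

For the first part of (8), compare the numbers $4\lambda_j^{-2}\sin^2(\lambda_ju/2)$ and $u^2/(1+\lambda_j^2r^2)$. If $\lambda_jr\le1$, both lie in $[u^2(1-\lambda_j^2r^2),u^2]$. If $\lambda_jr>1$, both lie in $[0,4\lambda_j^{-2}]$. Multiply the difference by $q^{2j}$ and sum over $j$.

The last assertions follow from (5), (7) and the boundedness of $\omega$. ∎

## 5. Separation of two solutions

Our coefficient is
$$\sigma(x)=\exp\big(\eta H(x)\big),\qquad H(x)=\sum_{j=1}^dh(x_j)A_j,\qquad0<\eta\le1, \tag{10}$$
with the following constant matrices.

* In case (S), $A_j=I$ for all $j$.
* In case (R), $A_1=A_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$.
* In case (D), $A_1=\operatorname{diag}(0,1)$ and $A_2=\operatorname{diag}(1,0)$.

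Thus $\sigma$ is periodic, uniformly elliptic, and of the form required in Theorem 3.1. Put
$$K(x,z)=H(x+z)-H(x),\qquad D(x,z)=\sigma(x+z)-\sigma(x).$$
With constants independent of $\eta$,
$$\|\sigma-I\|\le C\eta,\qquad\|K\|\le C\omega(|z|),\qquad\|D-\eta K\|\le C\eta^2\omega(|z|). \tag{11}$$
Since $\omega\le C\rho$, for small $\eta$ the coefficient $\sigma$ has modulus $\rho$ and $\|\sigma-I\|\le\delta$.

The mean of $KK^*$ over a period cell in $x$ is $\bar A(z)=\sum_jV(z_j)A_jA_j^*$. Explicitly,
$$\bar A(z)=\Big(\sum_jV(z_j)\Big)I\ \text{ in cases (S), (R)},\qquad\bar A(z)=\operatorname{diag}\big(V(z_2),V(z_1)\big)\ \text{ in case (D)}.$$

**Lemma 5.1.** *There is a matrix-valued function $\chi\in C^2(\mathbb R^d\times\mathbb R^d)$, periodic in $x$, such that $\Delta_x\chi=\bar A-KK^*$ and*
$$|\nabla_x^a\nabla_z^b\chi(x,z)|\le C\,\omega(|z|)^a\,|z|^{2-a-b}\qquad\text{for }a+b\le2. \tag{12}$$

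**Proof.** Write $H(x)=\sum_{\xi\in\Lambda}c_\xi e^{i\xi\cdot x}$, where $\Lambda=\{\pm\lambda_ke_j\}$ and $\|c_{\pm\lambda_ke_j}\|\le Cq^k/\lambda_k$. Let $p_\xi(z)=e^{i\xi\cdot z}-1$. Then
$$\sum_\xi\|c_\xi\|<\infty,\qquad\sum_\xi\|c_\xi\|\,|p_\xi(z)|\le C\omega(|z|). \tag{13}$$
Define
$$\chi(x,z)=\sum_{\xi+\zeta\ne0}c_\xi c_\zeta^*\,\frac{p_\xi(z)p_\zeta(z)}{|\xi+\zeta|^2}\,e^{i(\xi+\zeta)\cdot x}.$$
It is real, by the symmetry $(\xi,\zeta)\mapsto(-\xi,-\zeta)$.

Let $M=\max(|\xi|,|\zeta|)$. By lacunarity, $\xi+\zeta\ne0$ implies $|\xi+\zeta|\ge M/2$. So the derivative $\nabla_x^a\nabla_z^b$ of the $(\xi,\zeta)$ term is bounded by
$$C\|c_\xi\|\|c_\zeta\|\,M^{a-2}\,|\nabla^b(p_\xi p_\zeta)|.$$
We have $|p_\xi|\le\min(2,M|z|)$, $|\nabla p_\xi|\le M$ and $|\nabla^2p_\xi|\le M^2$, and the same bounds hold for $p_\zeta$. Hence $M^{a-2}|\nabla^b(p_\xi p_\zeta)|$ is at most
$$C|z|^{2-b}\ \text{ if }a=0,\qquad C|z|^{1-b}\big(|p_\xi|+|p_\zeta|\big)\ \text{ if }a=1,\qquad|p_\xi||p_\zeta|\ \text{ if }a=2.$$
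By (13), all the differentiated series converge locally uniformly, and (12) holds. Finally, $-\Delta_x\chi$ is the Fourier series of $KK^*$ without its constant term $\bar A$. ∎

In what follows $\varepsilon>0$ is a regularization parameter, and
$$R=\sqrt{|z|^2+\varepsilon^2}.$$
To a function $f_\varepsilon(z)$ we associate the matrix field
$$G_\varepsilon=d^{-1}(\Delta f_\varepsilon)I\ \text{ in cases (S), (R)},\qquad G_\varepsilon=\nabla^2f_\varepsilon\ \text{ in case (D)}.$$
In the first two cases $DD^*$ is a multiple of $I$. So in all three cases
$$DD^*:\nabla^2f_\varepsilon=DD^*:G_\varepsilon,\qquad\Delta f_\varepsilon=I:G_\varepsilon. \tag{14}$$

**Proposition 5.2.** *Let $0<r_0\le1/(4\lambda_1)$. Suppose that for each $\varepsilon\in(0,r_0]$ there is a function $f_\varepsilon$ such that $f_\varepsilon$ and $G_\varepsilon$ are $C^2$ on $\{|z|\le r_0\}$. Suppose that on this ball, with $c,C>0$ independent of $\varepsilon$:*

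* **(L1)** *$\sup\{|f_\varepsilon(z)|:|z|\le r,\ \varepsilon\le r\}\to0$ as $r\to0$;*
* **(L2)** *$|\nabla^bG_\varepsilon(z)|\le CR^{-b}\omega(R)^{-2}$ for $b=0,1,2$;*
* **(L3)** *$\big(\bar A(z)+V(\varepsilon)I\big):G_\varepsilon(z)\ge c$.*

*Then for all sufficiently small $\eta$, the coefficient (10) has properties (a) and (b) of Theorem 3.1.*

**Proof.** *Step 1: the perturbed system.* Let $W$ and $B$ be independent Brownian motions in $\mathbb R^d$. The system
$$dX^\varepsilon=\sigma(X^\varepsilon)dW,\qquad dY^\varepsilon=\sigma(Y^\varepsilon)dW+\eta\sqrt{V(\varepsilon)}\,dB,\qquad X_0^\varepsilon=Y_0^\varepsilon=x_0,$$
has bounded continuous coefficients, so it has a weak solution. Put $Z^\varepsilon=Y^\varepsilon-X^\varepsilon$. The generator $\mathcal L$ of $(X^\varepsilon,Z^\varepsilon)$ is given by
$$2\mathcal L=\sigma\sigma^*(x):\nabla_x^2+2\sum_{i,j}(\sigma(x)D^*)_{ij}\,\partial_{x_i}\partial_{z_j}+\big(DD^*+\eta^2V(\varepsilon)I\big):\nabla_z^2 .$$

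*Step 2: the test function.* Let
$$P_\varepsilon(x,z)=\chi(x,z):G_\varepsilon(z),\qquad F_\varepsilon=f_\varepsilon+\eta^2P_\varepsilon .$$
All $O(\cdot)$ terms below are uniform in $x\in\mathbb R^d$, $|z|\le r_0$, $\varepsilon\le r_0$ and $\eta\le1$. By (14), (11) and (L2),
$$2\mathcal Lf_\varepsilon=\eta^2\big(KK^*+V(\varepsilon)I\big):G_\varepsilon+O(\eta^3). \tag{15}$$
By (12), (L2) and the Leibniz rule,
$$|P_\varepsilon|\le\frac{CR^2}{\omega(R)^2},\qquad|\nabla_x^2P_\varepsilon|\le C,\qquad|\nabla_x\nabla_zP_\varepsilon|\le\frac C{\omega(R)},\qquad|\nabla_z^2P_\varepsilon|\le\frac C{\omega(R)^2}. \tag{16}$$
The corresponding coefficients of $2\mathcal L-\Delta_x$ satisfy
$$\|\sigma\sigma^*-I\|\le C\eta,\qquad\|\sigma D^*\|\le C\eta\,\omega(R),\qquad\|DD^*+\eta^2V(\varepsilon)I\|\le C\eta^2\omega(R)^2 .$$
Therefore
$$2\mathcal LP_\varepsilon=\Delta_xP_\varepsilon+O(\eta)=(\bar A-KK^*):G_\varepsilon+O(\eta). \tag{17}$$
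In $\mathcal LF_\varepsilon$ the terms of (15) and (17) containing $KK^*$ cancel. By (L3),
$$2\mathcal LF_\varepsilon=\eta^2\big(\bar A+V(\varepsilon)I\big):G_\varepsilon+O(\eta^3)\ge\tfrac12c\,\eta^2 \tag{18}$$
as soon as $\eta\le\eta_0$, where $\eta_0>0$ does not depend on $\varepsilon$. Fix such an $\eta$.

*Step 3: exit times.* For $r\le r_0$ let
$$\beta(r)=\sup\{|F_\varepsilon(x,z)|:x\in\mathbb R^d,\ |z|\le r,\ \varepsilon\le r\}.$$
By (L1), (16) and $\omega(r)/r\to\infty$, we have $\beta(r)\to0$ as $r\to0$. For a continuous path $Z$, let $\tau_r(Z)=\inf\{t:|Z_t|\ge r\}$. Apply Itô's formula to $F_\varepsilon(X^\varepsilon,Z^\varepsilon)$ up to the time $t\wedge\tau_r(Z^\varepsilon)$, use (18), and let $t\to\infty$. This gives
$$E\,\tau_r(Z^\varepsilon)\le\frac{8\beta(r)}{c\,\eta^2}\qquad\text{for }\varepsilon\le r\le r_0. \tag{19}$$

*Step 4: removing the extra noise.* The coefficients are bounded, so the laws of $(X^\varepsilon,Y^\varepsilon,W)$ are tight for locally uniform convergence. Let $(X,Y,W)$ be a limit in law along a sequence $\varepsilon\to0$.

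Since $\sigma$ is bounded and continuous and $V(\varepsilon)\to0$, the limit is a continuous martingale in its own filtration, with the covariations of the system $dX=\sigma(X)dW$, $dY=\sigma(Y)dW$. Hence $W$ is a Brownian motion in that filtration. The martingales $X-x_0-\int\sigma(X)dW$ and $Y-x_0-\int\sigma(Y)dW$ have zero quadratic variation. So $X$ and $Y$ both solve (4) with the same $W$.

The functional $\tau_r$ is lower semicontinuous, so (19) holds for $Z=Y-X$ and every $r\le r_0$. Since $\inf\{t:X_t\ne Y_t\}\le\tau_r(Z)$, letting $r\to0$ proves (a).

*Step 5: strong solutions.* We use the standard dual of the Yamada–Watanabe argument (compare [C]). Solutions of (4) are unique in law [SV]. Since $W=\int\sigma(X)^{-1}dX$, the joint law of $(X,W)$ on $[0,T]$ is also unique. Suppose that a strong solution existed on $[0,T]$. Then there would be a measurable map $\Psi$ such that every solution satisfies $X|_{[0,T]}=\Psi(W|_{[0,T]})$ almost surely. The two solutions in (a) would agree on $[0,T]$, a contradiction. This proves (b). ∎

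## 6. Non-uniqueness when $\sigma$ is scalar or a rotation

**Proof of Theorem 3.1 in cases (S) and (R).** Apply Section 4 with $\gamma=\gamma_d$ and $q=3/2$, and take $r_0=1/(4\lambda_1)$. With the operator $\mathcal N$ of (3), put
$$\phi(r)=\frac1{r^2w(r)},\qquad\phi_\varepsilon(u)=\phi\big(\sqrt{u^2+\varepsilon^2}\big),\qquad f_\varepsilon=\mathcal N\phi_\varepsilon .$$
Then $G_\varepsilon=d^{-1}\phi(R)I$, which is smooth in $z$.

Since $\phi$ is decreasing,
$$0\le f_\varepsilon(z)\le\int_0^{|z|}\gamma_d(u)\phi(u)\,du .$$
The integral converges by (5) and (7), so (L1) holds.

By (6) and (7), $|\phi^{(j)}(r)|\le Cr^{-j}\omega(r)^{-2}$ for $j\le2$. Together with $|\nabla R|\le1$ and $|\nabla^2R|\le C/R$, this gives (L2).

Finally, (7) with $r=R$ gives
$$\big(\bar A(z)+V(\varepsilon)I\big):G_\varepsilon=\Big(\sum_jV(z_j)+V(\varepsilon)\Big)\phi(R)\ge\frac{\mu(R)^2}{2w(R)}\ge c,$$
which is (L3). Proposition 5.2 completes the proof. ∎

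## 7. Non-uniqueness: the general planar case

In the plane, the functions of Section 6 lose a logarithm, because planar Brownian motion is recurrent. In case (D) the averaged operator is approximately a multiple of
$$L_0=(z_2^2+\varepsilon^2)\,\partial_1^2+(z_1^2+\varepsilon^2)\,\partial_2^2,\qquad\partial_i=\partial/\partial z_i .$$
This operator pushes the logarithm of a suitable gauge upwards at a positive rate, which removes the loss.

**Lemma 7.1.** *There are an absolute constant $c_0>0$ and a smooth function $N(z_1,z_2,\varepsilon)$ on $\mathbb R^3\setminus\{0\}$, homogeneous of degree one, such that $R\le N\le2R$ and $L_0\log N\ge c_0$.*

**Proof.** Let $Q=z_1^4+z_2^4+\varepsilon^4$. The functions $L_0\log R$ and $L_0\log Q$ are continuous and homogeneous of degree $0$ in $(z_1,z_2,\varepsilon)$. It therefore suffices to work on the unit sphere. Direct computation gives
$$L_0\log R=\frac{(z_1^2-z_2^2)^2+\varepsilon^2|z|^2+2\varepsilon^4}{R^4},\qquad L_0\log Q\,\Big|_{\varepsilon=0}=\frac{8z_1^2z_2^2}{z_1^4+z_2^4}.$$
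The first function is nonnegative. It vanishes only at the four points where $\varepsilon=0$ and $z_1^2=z_2^2$, and at these points the second function equals $4$. By compactness, there is $\kappa\in(0,1/8]$ such that
$$(1-4\kappa)L_0\log R+\kappa L_0\log Q$$
has a positive minimum $c_0$ on the sphere. Take $N=R\,(3Q/R^4)^\kappa$. Since $R^4/3\le Q\le R^4$, we have $R\le N\le2R$. ∎

**Proof of Theorem 3.1 in case (D).** Apply Section 4 with $\gamma(r)=r$ and a number $q\in(1,3/2]$ to be chosen below. Let $r_0\le1/(4\lambda_1)$, so that $N\le1/\lambda_1$ when $|z|,\varepsilon\le r_0$. Define
$$f_\varepsilon(z)=\int_0^{N(z,\varepsilon)}\frac{dr}{r\,w(r)} .$$
The integral converges by (5) and (7). Since $N\le2R$, (L1) holds.

We have $\nabla f_\varepsilon=w(N)^{-1}\nabla\log N$. By homogeneity, $|\nabla^j\log N|\le C_jR^{-j}$ for $j\ge1$, with absolute constants. Also $w(N)\ge w(R)/4$, because $r^2w(r)$ is increasing. Hence (6) and (7) give
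$$|\nabla^{b+2}f_\varepsilon|\le CR^{-b-2}w(R)^{-1}\le CR^{-b}\omega(R)^{-2},\qquad b=0,1,2,$$
which is (L2).

It remains to check (L3). Put $\vartheta=\Theta(N)/w(N)$, so that $\vartheta\le14$ by (8). In the next two formulas the implied constants are absolute. By (6),
$$\partial_i^2f_\varepsilon=\frac1{w(N)}\Big(\partial_i^2\log N-\frac{Nw'(N)}{w(N)}(\partial_i\log N)^2\Big)=\frac1{w(N)}\Big(\partial_i^2\log N+O(\vartheta N^{-2})\Big).$$
By (8) with $r=N$, applied to $u=z_j$ and to $u=\varepsilon$,
$$V(z_j)+V(\varepsilon)=w(N)\Big(z_j^2+\varepsilon^2+O(\vartheta N^2)\Big).$$
Multiply these two formulas for $(i,j)=(1,2)$ and $(2,1)$, and add. With an absolute constant $C_0$, we obtain
$$\big(\bar A(z)+V(\varepsilon)I\big):\nabla^2f_\varepsilon\ge L_0\log N-C_0\vartheta\ge c_0-C_0\vartheta .$$

The constants $c_0$ and $C_0$ do not depend on $q$. We may therefore choose $q$ so close to $1$ that $14\,C_0(1-q^{-2})<c_0/2$. This fixes the sequence $(\lambda_k)$ and the function $h$. By (9), we can then choose $r_0$ so small that $C_0\vartheta\le c_0/2$ whenever $|z|,\varepsilon\le r_0$. Thus (L3) holds with $c=c_0/2$, and Proposition 5.2 completes the proof. ∎
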